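\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\zp}{\mathbb{Z}}
\newcommand{\kp}{\mathbb{K}}
\newcommand{\ap}{\mathbb{A}}
\newcommand{\fp}{\mathbb{F}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}

\title[Characteristic polynomials over rings]{Characteristic polynomials over rings in the time of matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the determinant and the characteristic polynomial of an $n\times n$ matrix over any commutative ring can be computed with $\Oc(n^\omega)$ operations and no division. We also give Monte Carlo algorithms for the characteristic polynomial which use $\Ot(n^\omega\log\|A\|)$ bit operations for an integer matrix $A$, and $\Ot(n^\omega d)$ field operations for a polynomial matrix of degree $d$. This closes the gap between the exponent of Kaltofen and Villard and that of matrix multiplication. The proofs rest on a fast way to extend a recurrent sequence of matrices, in which the recurrence is computed only up to a precision read from a Newton polygon.
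\end{abstract}

\maketitle

\section{Introduction}

Computing the characteristic polynomial $\chi_A=\det(yI-A)$ of an $n\times n$ matrix is one of the basic problems of exact linear algebra. Let $2<\omega\le 3$ be such that $n\times n$ matrices can be multiplied by division-free programs with integer constants and length $\Oc(n^\omega)$. For instance, one may take $\omega=3$ or $\omega=2.38$. Over a field, $\chi_A$ costs $\Oc(n^\omega)$ operations \cite{KG,NP}. These algorithms divide and branch, so they do not run over a general ring. Over $\zp$ or $\kp[x]$, they can be combined with Chinese remaindering, at the price of an extra factor $n$.

\smallskip
Removing this factor is an old problem. Without divisions, the methods of Strassen \cite{Str} and Berkowitz \cite{Ber} have exponent $\omega+1$. With the classical matrix product, Kaltofen \cite{Kal} lowered the exponent from $4$ to $3.5$. Kaltofen and Villard \cite{KV} reached $3.2$, and $2.697263$ with the fast products known in 2004. They obtained the same exponents for the bit complexity of the characteristic polynomial over $\zp$. For the \emph{determinant} over $\kp[x]$ and $\zp$, Storjohann \cite{St03,St05} then reached the exponent $\omega$, by methods which use divisions and do not give $\chi_A$. As far as we know, the exponent of \cite{KV} has since benefited only from progress on matrix multiplication, and it remains larger than $\omega$.

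\smallskip
In this paper we reach the exponent $\omega$ in all three settings. Our rule for choosing precisions resembles one that Weimann \cite{Wei} used for an unrelated problem, the factorization of bivariate polynomials.

\subsubsection*{Complexity model}
Over a commutative ring, we count the additions, subtractions and multiplications of a straight-line program. Over a field, divisions, zero tests and random draws are also allowed. Over $\zp$, we count bit operations, and we let $\|A\|=\max(2,\max|a_{ij}|)$. The notation $\Ot$ hides polylogarithmic factors in the size of the input. We freely use the softly linear algorithms for integers and univariate polynomials described in \cite{GG}.

\subsection{Fast division-free determinants}

\begin{thm}\label{thm:ring}
For each $n$, one can construct a straight-line program of length $\Oc(n^\omega)$, without divisions, which computes the characteristic polynomial, the determinant and the adjugate of any $n\times n$ matrix over any commutative ring.
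\end{thm}

The exponent is optimal, since the adjugate of
$\left(\begin{smallmatrix}I&X&0\\0&I&Y\\0&0&I\end{smallmatrix}\right)$
contains the product $XY$.

\begin{ex}
Let $A$ be a matrix over $\zp/M\zp$, or over any other commutative ring, and suppose that matrices are multiplied in the classical way. The costs for $\chi_A$ are:
\begin{itemize}
\item Berkowitz \cite{Ber}: $\Oc(n^4)$ ring operations.
\item Kaltofen and Villard \cite{KV}: $n^{3.2+o(1)}$ ring operations.
\item Theorem \ref{thm:ring}: $\Oc(n^3)$ ring operations, as for Gaussian elimination over a field.
\end{itemize}
\end{ex}

\subsection{Integer and polynomial matrices}
Theorem \ref{thm:ring} says nothing about the size of intermediate results. The next theorem takes it into account.

\begin{thm}\label{thm:size}
There is a randomized algorithm which returns, with probability at least $2/3$, the minimal polynomial and the characteristic polynomial of an $n\times n$ matrix $A$. It uses
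\begin{enumerate}
\item $\Ot(n^\omega\log\|A\|)$ bit operations if $A$ has integer entries;
\item $\Ot(n^\omega d)$ operations in a field $\kp$ if $A$ has entries in $\kp[x]$ of degree at most $d$, where $d\ge1$.
\end{enumerate}
If $\kp$ has characteristic $p$ with $0<p\le n$, we assume that $\kp$ is perfect and count a $p$-th root as one operation.
\end{thm}

\begin{ex}
Let $A$ be the adjacency matrix of a graph with $n$ vertices. Its characteristic polynomial has $\Oc(n^2\log n)$ bits. With the matrix products used in \cite{KV}, the bit costs are:
\begin{itemize}
\item Chinese remaindering: $\Oc(n^{3.38})$.
\item Kaltofen and Villard \cite{KV}: $\Oc(n^{2.70})$.
\item Theorem \ref{thm:size}: $\Oc(n^{2.38})$.
\end{itemize}
\end{ex}

\subsection{Fast extension along a slope}
In \cite{Wei}, a bivariate polynomial is first factored over power series. The analytic factors are truncated along a line whose slope is read from the Newton polygon, and not at the top of the bounding box. They then take no more room than the input. Their products are nevertheless exact, because the polynomials being sought lie below that line. We use no theorem of \cite{Wei}, but we truncate another analytic factorization in a similar way.

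Let $(\ap,\pi)$ be one of the following:
\begin{itemize}
\item[(P)] $\ap=R[z]$ for a commutative ring $R$, and $\pi=z$;
\item[(Z)] $\ap=\zp$, and $\pi=p$ is an odd prime.
\end{itemize}
An \emph{operation} means an operation in $R$ in case (P), and $\Ot(\log p)$ bit operations in case (Z). We write $\hat\ap$ for the $\pi$-adic completion. An element has \emph{length at most $N$} if its degree is less than $N$ in case (P), or if its absolute value is less than $p^N/2$ in case (Z). Such an element is determined by its class modulo $\pi^N$.

Let $s=(s_k)_{k\ge0}$ be a sequence of $m\times m$ matrices over $\ap$. We consider the block Hankel matrices
$$
H=(s_{i+j})_{i,j\ge0},\qquad H_\ell=(s_{i+j})_{0\le i,j<\ell}.
$$

\begin{defi}
Let $\lambda,\ell\ge1$ be integers. The sequence $s$ has \emph{slope} $\lambda$ if the entries of $s_k$ have length at most $\lambda(k+1)$ for all $k$. It is \emph{$\ell$-regular} if $H_\ell$ has a square submatrix $H[I,J]$ which is invertible over $\hat\ap$ and satisfies
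$$
H=H[\cdot,J]\;H[I,J]^{-1}\,H[I,\cdot].
$$
It is \emph{$\ell$-standard} if moreover $H_\ell$ is congruent modulo $\pi$ to the matrix with identity blocks on the antidiagonal and zero blocks elsewhere.
\end{defi}

\begin{thm}\label{thm:extend}
Suppose that $s$ has slope $\lambda$. Given $s_0,\ldots,s_{2\ell-1}$, one can compute $s_{2\ell},\ldots,s_{4\ell-1}$ with
\begin{enumerate}
\item $\Oc(m^\omega\lambda\ell^2\log^3(2\lambda\ell))$ operations, without divisions or tests, if we are in case {\rm(P)} and $s$ is $\ell$-standard;
\item $\Ot(m^\omega\lambda\ell^2)$ operations if $\ap/\pi$ is a field and $s$ is $\ell$-regular.
\end{enumerate}
\end{thm}

The series $G=\sum s_ky^k$ factors as $QD^{-1}$, where $Q$ and $D$ are polynomial in $y$ but are power series in $\pi$. In \cite{KV}, such a denominator $D$ is computed to a precision of order $\lambda n$, the full height of the Newton polygon of $\chi_A$. But the support of $G$ lies below a line of slope $\lambda$. If all we want from $QD^{-1}$ is the next $2\ell$ terms, precision $4\lambda\ell$ is enough, and the result is exact.

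\subsection{Main lines of the proof of Theorem \ref{thm:ring}}
Let $n$ be a power of two.

\smallskip
$\bullet$ We replace $A$ by $B=Z+z(A-Z)$, where $Z$ is the shift matrix. Suitable $m\times m$ submatrices of the powers of $B$ form a sequence of slope $1$ which is $(n/m)$-standard.

$\bullet$ We let $m=n,n/2,\ldots,1$. At size $m$ we know $2n/m$ terms. Theorem \ref{thm:extend} doubles this number, which is just what size $m/2$ requires. There are $m^2$ entries, each supported in a triangle of area $\Oc((n/m)^2)$, so the total volume stays $\Oc(n^2)$.

$\bullet$ At size $1$, the recurrence of the sequence is $\chi_B$, and we set $z=1$.

\begin{rem}
Several ingredients are borrowed. Projected Krylov sequences come from Wiedemann \cite{Wie} and Coppersmith \cite{Cop}, and their generic behaviour was analysed by Villard \cite{Vil}. The deformation in $z$ is Strassen's \cite{Str}. It was combined with Krylov sequences, at a well chosen integer matrix, in \cite{Kal} and in \cite{KV}, which is the work closest to ours. Halving one dimension while doubling another is familiar from \cite{KG,St03,GJV,KL}. Our contribution is the descent through all block sizes, with a recurrence known only to low precision at each step.
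\end{rem}

\subsection{Organisation of the paper}
Section \ref{sec:ext} proves Theorem \ref{thm:extend} and describes the descent. Section \ref{sec:app} derives Theorems \ref{thm:ring} and \ref{thm:size}.

\section{Fast extension of matrix sequences}\label{sec:ext}

\subsection{Truncated arithmetic}
Over any ring, commutative or not, two polynomials of degree less than $L$ can be multiplied with $\Oc(L\log L\log\log L)$ additions, subtractions and multiplications \cite{CK}. We apply this to rings of $m\times m$ matrices, after a Kronecker substitution in case (P). It follows that two $m\times m$ matrices over $(\ap/\pi^N)[y]$ of degree less than $L$ can be multiplied with
\begin{equation}\label{eq:cost}
\Oc(m^\omega LN\log^2(2LN))\ \text{ in case (P)},\qquad \Ot(m^\omega LN)\ \text{ in case (Z)}
\end{equation}
operations. In case (P), no division or test occurs.

A \emph{block column} $X=(X_0;\ldots;X_{\ell-1})$ is a column of $\ell$ blocks of size $m\times m$. Put
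\begin{equation}\label{eq:SP}
S=\sum_{k=0}^{2\ell-2}s_ky^k,\qquad P=\sum_{j=0}^{\ell-1}X_jy^{\ell-1-j}.
\end{equation}
For $0\le i<\ell$, the $i$-th block of $H_\ell X$ is the coefficient of $y^{\ell-1+i}$ in $SP$. Hence $H_\ell X$ modulo $\pi^N$ costs one product \eqref{eq:cost} with $L=2\ell$.

\subsection{Regular sequences}
Let $E$ be the $\hat\ap$-module spanned by the columns of $H_\ell$, and let $b=(s_\ell;\ldots;s_{2\ell-1})$.

\begin{lem}\label{lem:regular}
Suppose that $s$ is $\ell$-regular.
\begin{enumerate}
\item The columns of $b$ belong to $E$.
\item If $c$ is a vector over $\hat\ap$ and $\pi c\in E$, then $c\in E$.
\item If $H_\ell X\equiv b \pmod{\pi^N}$, then
$$
s_{k+\ell}\equiv\sum_{j=0}^{\ell-1}s_{k+j}X_j\pmod{\pi^N}\qquad\text{for all }k\ge0.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi=H[\cdot,J]\,H[I,J]^{-1}$. Every linear combination $c$ of columns of $H$ satisfies $c=\Pi\,c[I]$. Conversely, this equation expresses $c$ as a combination of the columns indexed by $J$. These lie in the first $\ell$ block columns, which gives (1).

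The set $I$ lies in the first $\ell$ block rows. So $E$ is defined by the same equation, with $\Pi$ restricted to these rows. This gives (2), because $\pi$ is not a zero divisor in $\hat\ap$.

For (3), stack the matrices $s_{k+\ell}-\sum_js_{k+j}X_j$ for all $k\ge 0$. Each column $c$ of the result is a combination of columns of $H$, and $c[I]\equiv0\pmod{\pi^N}$ by hypothesis. Hence $c=\Pi\,c[I]\equiv0\pmod{\pi^N}$.
\end{proof}

\subsection{Solving the Hankel system}
We first work modulo $\pi$. In the standard case, it is enough to reverse the order of the blocks. Over a field $k$, we use the following result \cite{GJV,JNSV}. Let $F\in k[y]^{m\times 3m}$, $\sigma\ge1$ and $t\in\mathbb{N}^{3m}$, and write $\deg_t u=\max_i(\deg u_i+t_i)$. With $\Ot(m^\omega\sigma)$ operations, one can compute a basis $(e_i)$ of the module
$$
\{u\in k[y]^{3m}:\ Fu\equiv0\bmod y^\sigma\}
$$
such that $\deg_t\big(\sum a_ie_i\big)=\max_i(\deg a_i+\deg_te_i)$ for all $a_i\in k[y]$.

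\begin{lem}\label{lem:residue}
Over a field $k$, let $c$ be a block column such that $H_\ell X=c$ has a solution. One can find a solution with $\Ot(m^\omega\ell)$ operations.
\end{lem}

\begin{proof}
Let $C=\sum c_iy^i$. By \eqref{eq:SP}, $X$ is a solution if and only if
$$
SP-Q-y^{\ell-1}C\equiv0\pmod{y^{2\ell-1}}
$$
for some $Q$ of degree at most $\ell-2$. Consider the module of vectors $(u,q,w)\in k[y]^{3m}$ with $Su-q-y^{\ell-1}Cw\equiv0\pmod{y^{2\ell-1}}$. Give the shifts $0$, $1$ and $\ell-1$ to the three blocks, and compute a basis as above.

Call a vector \emph{short} if its shifted degree is at most $\ell-1$. This means that $\deg u\le\ell-1$, $\deg q\le\ell-2$ and $w$ is constant. Since the system has a solution, every $w\in k^m$ occurs in a short vector of the module. This vector is a $k[y]$-combination of short basis vectors. Setting $y=0$, we see that the $w$-parts of the short basis vectors span $k^m$. By Gaussian elimination, we find $m$ constant combinations of them whose $w$-parts form the identity matrix. Their $u$-parts form a suitable $P$.
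\end{proof}

The passage to higher precision is the divide and conquer form of Dixon's lifting \cite{Dix}. It does not require $H_\ell$ to be invertible.

\begin{prop}\label{prop:solve}
Let $s$ be as in point {\rm(1)} or {\rm(2)} of Theorem \ref{thm:extend}. Let $c$ be a block column whose columns are congruent modulo $\pi^N$ to elements of $E$. One can compute $X$ such that $H_\ell X\equiv c\pmod{\pi^N}$ with respectively $\Oc(m^\omega\ell N\log^3(2\ell N))$ operations, without divisions or tests, or $\Ot(m^\omega\ell N)$ operations.
\end{prop}

\begin{proof}
For $N=1$, reverse the blocks or use Lemma \ref{lem:residue}. Otherwise let $h=\lceil N/2\rceil$, and compute recursively a solution $X'$ modulo $\pi^h$. Set
$$
c'=(c-H_\ell X')/\pi^h .
$$
Write $c=c_0+\pi^Ne$, where the columns of $c_0$ lie in $E$. The columns of $c_0-H_\ell X'$ lie in $E$ and are divisible by $\pi^h$. By Lemma \ref{lem:regular}(2), their quotients by $\pi^h$ lie in $E$. So the columns of $c'$ are congruent modulo $\pi^{N-h}$ to elements of $E$. We compute recursively $X''$ with $H_\ell X''\equiv c'\pmod{\pi^{N-h}}$, and return $X'+\pi^hX''$.

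In case (P), the division by $\pi^h$ only shifts coefficients. The recursion has $N$ leaves and depth $\Oc(\log 2N)$. At each depth, the precisions add up to at most $N$, and each node makes one product by $H_\ell$. The bounds follow from \eqref{eq:cost}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:extend}}
We use the following algorithm.

\begin{algorithm}[ht]
\caption{\texttt{Extend}}
\KwIn{The terms $s_0,\ldots,s_{2\ell-1}$ and the slope $\lambda$}
\KwOut{The terms $s_0,\ldots,s_{4\ell-1}$}
$N\gets4\lambda\ell$\;
Find $X$ such that $H_\ell X\equiv b\pmod{\pi^N}$\;
$D\gets I-\sum_{j<\ell}X_jy^{\ell-j}$\;
$Q\gets\big(\sum_{k<\ell}s_ky^k\big)D\bmod(y^\ell,\pi^N)$\;
$\tilde G\gets QD^{-1}\bmod(y^{4\ell},\pi^N)$\;
\Return{the coefficients of $\tilde G$, lifted to entries of length at most $N$}
\end{algorithm}

Step 2 is possible by Lemma \ref{lem:regular}(1) and Proposition \ref{prop:solve}. Let $G=\sum_{k\ge0}s_ky^k$. For $k\ge0$, the coefficient of $y^{k+\ell}$ in $GD$ is $s_{k+\ell}-\sum_js_{k+j}X_j$. It vanishes modulo $\pi^N$ by Lemma \ref{lem:regular}(3). Hence $GD\equiv Q$ and $G\equiv QD^{-1}$ modulo $\pi^N$. For $k<4\ell$, the entries of $s_k$ have length at most $\lambda(k+1)\le N$. So the output is exact.

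Since $D\equiv I\pmod y$, the inverse at step 5 is given by the iteration $W\gets2W-WDW$, started from $W=I$. It involves no division. Steps 4 and 5 thus cost $\Oc(\log 2\ell)$ products \eqref{eq:cost} with $L\le4\ell$. Together with Proposition \ref{prop:solve}, this gives the stated bounds. \hfill$\square$

\subsection{Divide and conquer on the block size}\label{ssec:descent}
Let $B\in\ap^{n\times n}$ and let $\nu$ be a power of two. A \emph{chain of projections} consists of matrices $U_m,V_m\in\ap^{n\times m}$ for $m=\nu,\nu/2,\ldots,1$, such that $U_{m/2}$ is made of columns of $U_m$ and $V_{m/2}$ is made of columns of $V_m$. It defines the sequences
$$
s^{(m)}_k=U_m^{\top}B^kV_m,\qquad k\ge0.
$$

\begin{prop}\label{prop:descent}
Given $s_0^{(\nu)}$ and $s_1^{(\nu)}$, one can compute $s^{(1)}_0,\ldots,s^{(1)}_{2\nu-1}$ with
\begin{enumerate}
\item $\Oc(\nu^\omega)$ operations, without divisions or tests, if we are in case {\rm(P)} and each $s^{(m)}$ is $(\nu/m)$-standard of slope $1$;
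\item $\Ot(\nu^\omega\lambda)$ operations if $\ap/\pi$ is a field and each $s^{(m)}$ is $(\nu/m)$-regular of slope $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\ell=\nu/m$, and suppose that we know $2\ell$ terms of $s^{(m)}$, as we do for $m=\nu$. Algorithm \texttt{Extend} gives $4\ell$ terms. Extracting submatrices gives $4\ell=2\nu/(m/2)$ terms of $s^{(m/2)}$, and we iterate. In the first case, the total cost is bounded by a constant times
$$
\sum_{\ell=1,2,4,\ldots}(\nu/\ell)^\omega\,\ell^2\log^3(2\ell)=\nu^\omega\sum_{\ell=1,2,4,\ldots}\ell^{\,2-\omega}\log^3(2\ell),
$$
and the last series converges because $\omega>2$. In the second case, each of the $\log_2\nu$ steps costs $\Ot(\nu^\omega\lambda)$.
\end{proof}

\section{Application to characteristic polynomials}\label{sec:app}

\subsection{Proof of Theorem \ref{thm:ring}}
Let $A\in R^{n\times n}$. Padding $A$ with zero rows and columns multiplies $\chi_A$ by a power of $y$. So we may assume that $n=\nu$ is a power of two.

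Let $e_0,\ldots,e_{n-1}$ be the canonical basis. Define $Z$ by $Ze_i=e_{i+1}$ for $i<n-1$ and $Ze_{n-1}=0$. We work in case (P) with
$$
B=Z+z(A-Z).
$$
For $m\ell=n$, we set
$$
U_m=(e_{a\ell+\ell-1})_{0\le a<m},\qquad V_m=(e_{a\ell})_{0\le a<m}.
$$
This is a chain of projections: $U_{m/2}$ consists of the columns of $U_m$ with odd $a$, and $V_{m/2}$ of the columns of $V_m$ with even $a$. Moreover $s_0^{(n)}=I$ and $s_1^{(n)}=B$.

\begin{lem}\label{lem:standard}
Each sequence $s^{(m)}$ is $(n/m)$-standard of slope $1$.
\end{lem}

\begin{proof}
The entries of $B^k$ have degree at most $k$ in $z$, which gives the slope. We have $H=\mathcal L\mathcal K$, where $\mathcal L$ has block rows $U_m^\top B^i$ and $\mathcal K$ has block columns $B^jV_m$. Let $\mathcal L_\ell$ and $\mathcal K_\ell$ be the $n\times n$ matrices formed by their first $\ell=n/m$ blocks, so that $H_\ell=\mathcal L_\ell\mathcal K_\ell$.

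Modulo $z$, row $a$ of block $i$ of $\mathcal L_\ell$ is $e_{a\ell+\ell-1-i}^\top$, and column $a'$ of block $j$ of $\mathcal K_\ell$ is $e_{a'\ell+j}$. Their product is $1$ if $a=a'$ and $i+j=\ell-1$, and it is $0$ otherwise. So $H_\ell$ has the required reduction. Also $\mathcal L_\ell$ and $\mathcal K_\ell$ are permutation matrices modulo $z$, hence invertible over $R[[z]]$. Taking all rows and columns of $H_\ell$ for $I$ and $J$, we get
$$
H[\cdot,J]\,H_\ell^{-1}H[I,\cdot]=\mathcal L\mathcal K_\ell\,(\mathcal L_\ell\mathcal K_\ell)^{-1}\mathcal L_\ell\mathcal K=H.\qedhere
$$
\end{proof}

By Proposition \ref{prop:descent}, we obtain $2n$ terms of the scalar sequence $s^{(1)}$ with $\Oc(n^\omega)$ operations. Write $\chi_B=y^n-\sum_{j<n}X_jy^j$. The Cayley--Hamilton theorem gives $H_nX=b$, and $H_n$ is invertible over $R[[z]]$. So Proposition \ref{prop:solve} computes $X$ modulo $z^{n+1}$ with $\Oc(n^2\log^3(2n))$ operations. The $X_j$ have degree at most $n$ in $z$, so we know $\chi_B$ exactly. Setting $z=1$ gives $\chi_A$, whose constant term gives $\det A$.

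The resulting program has no division or test, and it does not depend on $R$. The entries of the adjugate are the partial derivatives of the determinant. By \cite{BS}, all first partial derivatives of a polynomial computed by a division-free program of length $L$ are computed by one of length $\Oc(L)$. This completes the proof. \hfill$\square$

\subsection{Generic projections}
From now on, $A$ is as in Theorem \ref{thm:size}. We write $\ap$ for $\zp$ or $\kp[x]$, and $\fp$ for its fraction field. Let $f\in\ap[y]$ be the minimal polynomial of $A$ and $r$ its degree. Let $\nu$ be the power of two with $n\le\nu<2n$. The next lemma is known \cite{Vil,KV}; we include a short proof.

\begin{lem}\label{lem:generic}
Let $\bV$ be an $n\times m$ matrix of indeterminates, and suppose that $m\ell\ge n$. The columns of $\bV,A\bV,\ldots,A^{\ell-1}\bV$ span an $A$-stable subspace of $\fp(\bV)^n$.
\end{lem}

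\begin{proof}
Let $W$ be the $A$-stable subspace generated by the columns of $\bV$. Consider vectors $v_1,\ldots,v_m\in W$ and integers $\kappa_i\ge0$ such that the $A^jv_i$ with $0\le j<\kappa_i$ form a basis of $W$. Such data exist: take the columns of $\bV$ in turn, and extend each chain as long as it stays independent of the previous vectors. Choose the data with $\sum\kappa_i^2$ minimal.

Suppose, after renumbering, that $\kappa_1\ge\kappa_2+2$. Replace $(\kappa_1,\kappa_2)$ by $(\kappa_1-1,\kappa_2+1)$, and $v_2$ by
$$
v_2'=v_2+\varepsilon A^{\kappa_1-\kappa_2-1}v_1.
$$
For $j<\kappa_2$, the vector $A^jv_2'-A^jv_2$ is a multiple of some $A^iv_1$ with $i\le\kappa_1-2$. So the new family without $A^{\kappa_2}v_2'$ spans the same hyperplane of $W$ as the old family without $A^{\kappa_1-1}v_1$. The remaining vector
$$
A^{\kappa_2}v_2'=A^{\kappa_2}v_2+\varepsilon A^{\kappa_1-1}v_1
$$
lies outside this hyperplane for $\varepsilon=0$ or for $\varepsilon=1$. This contradicts minimality.

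Hence the $\kappa_i$ differ by at most one, and $\kappa_i\le\lceil n/m\rceil\le\ell$. The matrix $(\bV,\ldots,A^{\ell-1}\bV)$ therefore has rank $\dim W$ when $\bV$ is specialized to $(v_1,\ldots,v_m)$. Its generic rank is no smaller, so its columns span $W$.
\end{proof}

Given $n\times\nu$ matrices $U$ and $V$, we let $U_m$ and $V_m$ be their first $m$ columns, and we define $s^{(m)}$ as in Subsection \ref{ssec:descent} with $B=A$. Over $\kp[x]$, we take $\pi=x-x_0$ with $x_0\in\kp$, which is case (P) for $z=x-x_0$. We may assume that $\kp$ has at least $\gamma n^2d$ elements, for a large constant $\gamma$. Otherwise we pass to an extension of degree $\Oc(\log(2nd))$, which costs only logarithmic factors.

\begin{prop}\label{prop:random}
Within the cost of Theorem \ref{thm:size}, one can draw $U$, $V$ and $\pi$ such that the following hold with probability at least $2/3$.
\begin{enumerate}
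\item[(a)] Each $s^{(m)}$ is $(\nu/m)$-regular.
\item[(b)] The matrix $H_r$ of $s^{(1)}$ is invertible modulo $\pi$.
\item[(c)] The distinct monic irreducible factors of $f$ remain pairwise coprime modulo $\pi$.
\end{enumerate}
Over $\kp[x]$, the entries of $U$ and $V$ lie in $\kp$. Over $\zp$, they lie in $[0,\beta)$ with $\beta=\Oc(n^2)$, and $\pi$ is a prime $p>\max(n,2)$ with $\log p=\Oc(\log n+\log\log(2\|A\|))$.
\end{prop}

\begin{proof}
Start with matrices $\bU,\bV$ of indeterminates. For each $m$, let $r_m\le n$ be the rank of $H$, and let $\ell=\nu/m$. Apply Lemma \ref{lem:generic} to $A$ and to $A^\top$. It shows that all columns of $H$ are combinations of its first $\ell$ block columns, and likewise for rows. So $H_\ell$ has a nonzero minor $\Delta_m\in\ap[\bU,\bV]$ of order $r_m$.

For $m=1$ we have $r_1=r$, and we may take $\Delta_1=\det H_r$. Indeed, $f(A)=0$ gives $r_1\le r$. Conversely, some vector $v$ has minimal polynomial $f$. Choose $u$ with $u^\top A^kv=0$ for $k<r-1$ and $u^\top A^{r-1}v=1$. For these two vectors, $\det H_r=\pm1$.

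Let $\rho\in\ap\setminus\{0\}$ be the product of the resultants of the pairs of distinct monic irreducible factors of $f$. Put $\Delta=\rho\prod_m\Delta_m$, and suppose that $\pi$ does not divide $\Delta(U,V)$. Then (b) and (c) hold. After specialization, $H$ has rank at most $r_m$, and $H_\ell$ has a submatrix of order $r_m$ which is invertible over $\hat\ap$. The corresponding Schur complement vanishes, which is (a).

It remains to bound the size of $\Delta$. Its degree in $\bU,\bV$ is $\Oc(n\log 2n)$. The minor $\Delta_m$ involves only terms $s_k^{(m)}$ with $k<2\ell$, and the sum of the $\ell$ over all $m$ is less than $4n$. The element $\rho$ is a product of at most $n^2$ differences of eigenvalues of $A$.

Over $\kp[x]$, the eigenvalues have degree at most $d$, for any extension of the degree valuation. So $\Delta$ has total degree $\Oc(n^2d)$ in $x,\bU,\bV$. We draw $x_0$ and the entries of $U,V$ from a set of $\gamma n^2d$ elements, and conclude by the Schwartz--Zippel lemma.

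Over $\zp$, we draw the entries in $[0,\beta)$ with $\beta=\gamma n^2$. Then $\Delta(U,V)\ne0$ with probability at least $9/10$. The eigenvalues have modulus at most $n\|A\|$, and
\begin{equation}\label{eq:height}
\text{the entries of } s_k^{(m)} \text{ have modulus at most } n^2\beta^2(n\|A\|)^k .
\end{equation}
Hence $\log_2|\Delta(U,V)|\le T$ for an explicit integer $T=\Oc(n^2\log(n\|A\|))$. We draw $p$ among the first $10T$ primes larger than $\max(n,2)$, which a sieve finds with $\Ot(T)$ bit operations. At most $T$ of them divide $\Delta(U,V)$.
\end{proof}

\subsection{The minimal polynomial}
Over $\kp[x]$, let $\lambda=d$. Over $\zp$, let $\lambda$ be the least integer with $p^\lambda>2n^2\beta^2\|A\|$. In both cases each $s^{(m)}$ has slope $\lambda$; over $\zp$ this follows from \eqref{eq:height}. Set
$$
N=\lambda(n+1).
$$
By the bounds on the eigenvalues, the coefficients of any monic divisor of $\chi_A$ in $\ap[y]$ have length at most $N$.

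\begin{prop}\label{prop:minpoly}
If {\rm(a)} and {\rm(b)} hold, one can compute $f$ with $\Ot(n^\omega\lambda)$ operations.
\end{prop}

\begin{proof}
We compute $U^\top V$ and $U^\top AV$, and then $2\nu$ terms of $s^{(1)}$ by Proposition \ref{prop:descent}. The Hankel matrix $H$ of this sequence has rank at most $r$. By (b), the sequence is $r$-regular and $r$ is the rank of $H_\nu$ modulo $\pi$. We compute this rank by Gaussian elimination.

Write $f=y^r-\sum_{j<r}X_jy^j$. Then $X$ is the unique solution of $H_rX=b$, where $b=(s^{(1)}_r;\ldots;s^{(1)}_{2r-1})$. Proposition \ref{prop:solve} gives $X$ modulo $\pi^N$, hence exactly, with $\Ot(nN)$ operations.
\end{proof}

\subsection{Recovering the multiplicities}
The last step is a variant of a reduction of Storjohann used in \cite{KV}. A bar denotes reduction modulo $\pi$.

\begin{prop}\label{prop:mult}
If {\rm(c)} holds, one can deduce $\chi_A$ from $f$ with $\Ot(n^\omega+n^2\lambda)$ operations.
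\end{prop}

\begin{proof}
The polynomials $f$ and $\chi_A$ have the same monic irreducible factors $g_i\in\ap[y]$. Write $f=\prod g_i^{a_i}$ and $\chi_A=\prod g_i^{b_i}$. For a rational number $\theta$, let
$$
f_\theta=\prod_{b_i/a_i=\theta}g_i^{a_i}.
$$
If $\theta=b/a$ in lowest terms, then $a$ divides each $a_i$ in this product. Hence $f_\theta=h_\theta^a$ with $h_\theta\in\ap[y]$ monic, and $\chi_A=\prod_\theta h_\theta^b$.

We compute $\bar\chi_A$ over the field $\ap/\pi$ by Theorem \ref{thm:ring}. By (c), the multiplicities of any root of $\bar g_i$ in $\bar\chi_A$ and in $\bar f$ have ratio $b_i/a_i$. So the $\bar f_\theta$ are obtained from the squarefree decompositions of $\bar f$ and $\bar\chi_A$, by taking the gcd of each part of the first with each part of the second. Each decomposition has $\Oc(\sqrt n)$ nonconstant parts, so this costs $\Ot(n^2)$ operations.

The $\bar f_\theta$ are monic and pairwise coprime, and their product is $\bar f$. Such a factorization has a unique monic lift modulo $\pi^N$, which can be computed with $\Ot(nN)$ operations \cite[Theorems 15.14 and 15.18]{GG}. This gives the $f_\theta$ exactly.

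It remains to extract the roots $h_\theta$ of the nonconstant $f_\theta$, for which $a\le n$. If the characteristic of $\kp$ divides $a$, we first take $p$-th roots term by term, until it no longer does. Over $\zp$ this case does not occur, since $p>n$. Now $a$ is invertible modulo $\pi$. Newton iteration on the reciprocal polynomial of $f_\theta$, whose constant term is $1$, gives $h_\theta$ modulo $\pi^N$ with $\Ot(N\deg f_\theta)$ operations. We multiply the $h_\theta^b$ modulo $\pi^N$, which gives $\chi_A$ exactly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:size}}
We draw $U$, $V$ and $\pi$ as in Proposition \ref{prop:random}, and apply Propositions \ref{prop:minpoly} and \ref{prop:mult}. We report a failure if some step cannot be carried out within its time bound. The output is correct whenever (a), (b) and (c) hold, hence with probability at least $2/3$.

The cost is $\Ot(n^\omega\lambda)$ operations. Over $\kp[x]$ we have $\lambda=d$, and the changes of variable between $x$ and $z$ cost $\Ot(n^2d)$. Over $\zp$ we have $\lambda\log p=\Oc(\log(n\|A\|))$, which gives $\Ot(n^\omega\log\|A\|)$ bit operations. \hfill$\square$

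\begin{rem}
When $f=\chi_A$, the algorithm is of Las Vegas type. In that case $r_m=n$ for all $m$. If $H_{\nu/m}$ is found to have rank $n$ modulo $\pi$ at each step of the descent, then (a) and (b) hold and the output is certified. We do not know how to certify the output within the same cost when $f\ne\chi_A$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BS} W. Baur and V. Strassen. The complexity of partial derivatives. \emph{Theoret. Comput. Sci.} 22, 1983.

\bibitem{Ber} S. J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. \emph{Inform. Process. Lett.} 18, 1984.

\bibitem{CK} D. G. Cantor and E. Kaltofen. On fast multiplication of polynomials over arbitrary algebras. \emph{Acta Inform.} 28, 1991.

\bibitem{Cop} D. Coppersmith. Solving homogeneous linear equations over GF(2) via block Wiedemann algorithm. \emph{Math. Comp.} 62, 1994.

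\bibitem{Dix} J. D. Dixon. Exact solution of linear equations using $p$-adic expansions. \emph{Numer. Math.} 40, 1982.

\bibitem{GG} J. von zur Gathen and J. Gerhard. \emph{Modern Computer Algebra}, third edition. Cambridge University Press, 2013.

\bibitem{GJV} P. Giorgi, C.-P. Jeannerod and G. Villard. On the complexity of polynomial matrix computations. In \emph{Proc. ISSAC}, 2003.

\bibitem{JNSV} C.-P. Jeannerod, V. Neiger, \'E. Schost and G. Villard. Fast computation of minimal interpolation bases in Popov form for arbitrary shifts. In \emph{Proc. ISSAC}, 2016.

\bibitem{Kal} E. Kaltofen. On computing determinants of matrices without divisions. In \emph{Proc. ISSAC}, 1992.

\bibitem{KV} E. Kaltofen and G. Villard. On the complexity of computing determinants. \emph{Comput. Complexity} 13, 2004.

\bibitem{KG} W. Keller-Gehrig. Fast algorithms for the characteristic polynomial. \emph{Theoret. Comput. Sci.} 36, 1985.

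\bibitem{KL} Y. Kinoshita and B. Li. Power series composition in near-linear time. In \emph{Proc. FOCS}, 2024.

\bibitem{NP} V. Neiger and C. Pernet. Deterministic computation of the characteristic polynomial in the time of matrix multiplication. \emph{J. Complexity} 67, 2021.

\bibitem{St03} A. Storjohann. High-order lifting and integrality certification. \emph{J. Symbolic Comput.} 36, 2003.

\bibitem{St05} A. Storjohann. The shifted number system for fast linear algebra on integer matrices. \emph{J. Complexity} 21, 2005.

\bibitem{Str} V. Strassen. Vermeidung von Divisionen. \emph{J. Reine Angew. Math.} 264, 1973.

\bibitem{Vil} G. Villard. Further analysis of Coppersmith's block Wiedemann algorithm for the solution of sparse linear systems. In \emph{Proc. ISSAC}, 1997.

\bibitem{Wei} M. Weimann. Improvements of convex-dense factorization of bivariate polynomials. arXiv:2501.06028, 2025.

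\bibitem{Wie} D. Wiedemann. Solving sparse linear equations over finite fields. \emph{IEEE Trans. Inform. Theory} 32, 1986.

\end{thebibliography}

\end{document}
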